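\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{conj}{Conjecture}
\renewcommand{\theconj}{\Alph{conj}}

\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ga}{\mathbb{G}_{\mathrm{a}}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
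\newcommand{\N}{\mathrm{N}}
\newcommand{\D}{\mathrm{d}}

\title[Manin's conjecture and actions of the additive group]{On Manin's conjecture for del Pezzo surfaces with non-reductive automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D45, 11G35, 14G05}

\begin{document}

\begin{abstract}
We count rational points of bounded height on surfaces with an action of the additive group. We obtain Manin's conjecture, with Peyre's constant and over any number field, for every du Val del Pezzo surface whose automorphism group is not reductive. This includes the cubic surface of type $\mathbf{A}_5$ and the surface of degree two of type $\mathbf{A}_7$, on which no algebraic group has a dense orbit.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Points of bounded height: surfaces with and without a dense orbit}

Let $X$ be a smooth projective surface over a number field $k$, let $\rho$ be the rank of $\Pic X$, and let $H$ be the height attached to an adelic metric on the anticanonical bundle. For $\mathcal{U} \subset X(k)$ and $B \geq 1$, we set
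\begin{equation*}
N(\mathcal{U};B) = \# \{ P \in \mathcal{U} : H(P) \leq B \}.
\end{equation*}
We call $X$ a weak del Pezzo surface if it is the minimal desingularization of a del Pezzo surface with at worst du Val singularities. For these surfaces, the conjecture of Manin \cite{FMT}, as refined by Peyre \cite{Pey95,Pey03}, reads as follows.

\begin{conj}
\label{Manin}
Let $X$ be a weak del Pezzo surface on which $X(k)$ is Zariski dense. There is a set $\mathcal{U} \subset X(k)$ with thin complement such that
\begin{equation}
\label{Formula}
N(\mathcal{U};B) \sim \alpha(X) \beta(X) \tau_H(X) \, B (\log B)^{\rho - 1}.
\end{equation}
\end{conj}

The formula \eqref{Formula} is well understood for equivariant compactifications of solvable groups. Tori were treated by Batyrev and Tschinkel \cite{BT}, and vector groups by Chambert-Loir and Tschinkel \cite{CLT}. A recent preprint of Takloo-Bighash, Tanimoto and Tschinkel \cite[Theorem 1]{TTT} covers all connected solvable groups, when the boundary has strict normal crossings.

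Singular del Pezzo surfaces of low degree have mostly been studied one at a time, through their universal torsors. Asymptotic formulas are known for a few cubic surfaces and, according to the account in \cite[\S 1.1]{CDH}, for a single surface of degree two. This is the surface of type $\mathbf{E}_7$ over $\mathbb{Q}$ considered by Baier and Browning \cite{BB}.

Here we deal with the weak del Pezzo surfaces whose automorphism group is not reductive. Cheltsov and Prokhorov \cite[Corollary 1.1]{CP} showed that they fall into $23$ geometric types. There are none in degree one, one in degree two ($\mathbf{A}_7$), three in degree three ($\mathbf{E}_6$, $\mathbf{A}_5 + \mathbf{A}_1$ and $\mathbf{A}_5$) and six in degree four.

Several of these surfaces have been treated before. The cubic surface of type $\mathbf{E}_6$ was handled over $\mathbb{Q}$ by de la Bret\`eche, Browning and Derenthal \cite{BBD}, and over imaginary quadratic fields by Derenthal and Frei \cite{DF}. Baier and Derenthal \cite{BD} settled the type $\mathbf{A}_5 + \mathbf{A}_1$ over $\mathbb{Q}$. For split quartic surfaces in the list, see \cite{DT,BrD,LB} over $\mathbb{Q}$ and \cite{FP} over number fields. To our knowledge, the types $\mathbf{A}_5$ and $\mathbf{A}_7$ were open over every number field. Our main result covers the whole list, with no splitting assumption.

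\begin{theorem}
\label{Theorem dP}
Let $X$ be a weak del Pezzo surface over a number field $k$. Assume that $X(k) \neq \emptyset$ and that $\Aut(X)$ is not reductive. Then \eqref{Formula} holds for the set $\mathcal{U}$ of rational points which lie on no curve of negative self-intersection of $X_{\bar{k}}$.
\end{theorem}

Unlike the torsor computations quoted above, our argument gives no explicit error term. On the other hand, it does not require $-K_X$ to be nef, and it applies in arbitrarily large Picard rank. We say that $X$ is an \emph{additive conic bundle} if there are a morphism $\pi : X \to \mathbf{P}^1$ and an open subset $T \subset \mathbf{P}^1$, both defined over $k$, with the following properties.
\begin{itemize}
\item The complement of $T$ consists of two geometric points.
\item We have $\pi^{-1}(T) \simeq T \times \mathbf{P}^1$ over $T$, and the translations $(t,x) \mapsto (t,x+u)$ extend to an action of $\Ga$ on $X$.
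\end{itemize}
The two remaining fibres may have any number of components, with any multiplicities. No group is assumed to act in the direction of $T$. We write $U = T \times \mathbf{A}^1$.

\begin{theorem}
\label{Theorem bundle}
Let $X$ be an additive conic bundle over a number field $k$. There is a thin set $Z \subset T(k)$ such that \eqref{Formula} holds for $\mathcal{U} = \{ (t,x) \in U(k) : t \notin Z \}$.
\end{theorem}

The set $Z$ is given explicitly in \eqref{Def Z}. The action of $\Ga$ allows us to replace the number of points on a fibre by an adelic volume, and the difficulty lies in summing these volumes over the base.

To state what is needed, view $T$ as a torus and let $\omega$ be a non-zero invariant $2$-form on $U = T \times \Ga$. On $U(k)$ we have $H = \prod_v H_v$, where $H_v = \| \omega^{-1} \|_v^{-1}$. Using the self-dual measure on $k_v$, we define
\begin{equation*}
W_v(t,\sigma) = \int_{k_v} H_v(t,x)^{-1-\sigma} \, \D x.
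\end{equation*}
Let $S$ be a sufficiently large finite set of places, and let $S_t = S \cup \{ \fp : t \notin T(\OO_{\fp}) \}$. For $i \in \{0,1\}$ we put
\begin{equation*}
\mathcal{Z}_i(\sigma) = \sum_{t \in T(k) \setminus Z} \ \prod_{\fp \in S_t \setminus S} \left( 1 + \frac1{\N \fp} \right)^{-i} \prod_{v \in S_t} W_v(t,\sigma),
\qquad
\kappa = \frac{\Res_{s=1} \zeta_k^S(s)}{2 \zeta_k^S(2)}.
\end{equation*}
A superscript $S$ means that the Euler factors above $S$ are omitted.

\begin{proposition}
\label{Proposition}
For $i \in \{0,1\}$, the quantity $\sigma^{\rho-1} \mathcal{Z}_i(\sigma)$ has a finite limit $c_i$ as $\sigma \to 0^+$. Moreover,
\begin{equation*}
\kappa c_1 = (\rho-1)! \, \alpha(X) \beta(X) \tau_H(X).
\end{equation*}
\end{proposition}

At a prime of $S_t \setminus S$, the size of $W_{\fp}(t,\sigma)$ is governed by the number of solutions in $k_{\fp}$ of certain equations $y^d = \gamma t$. Averages of such numbers are already central in \cite{BD}, for $d=2$ and $k = \mathbb{Q}$. They cannot be estimated trivially, since this can cost a large power of $\log B$.

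We separate two situations. If a point meets a fixed component of multiplicity one at a large prime, we obtain cancellation from this prime, using Poisson summation on $T$ as in \cite{BT}. For the other points an upper bound is enough. To get it, we sort the primes of $S_t$ according to the size of $\log \log \N \fp$, and we use the fact that the greatest common divisor of the orders of $t$ at the larger primes changes only a bounded number of times. The local integrals are computed in the manner of \cite{CLT}. The comparison with adelic volumes by smoothing, and the identification of the constant, follow a familiar pattern, for which we refer to \cite{BT,TTT}.

\subsection{Surfaces of degree two and three}

Theorem \ref{Theorem dP} applies to all $k$-forms with a smooth rational point of the cubic surfaces of types $\mathbf{E}_6$, $\mathbf{A}_5 + \mathbf{A}_1$ and $\mathbf{A}_5$, and of the surface of degree two of type $\mathbf{A}_7$. For the last two types, the identity component of the automorphism group is $\Ga$ (see \cite{CP}). We spell out one example of each. The Weil height is taken relative to $k$, and $c>0$ denotes Peyre's constant.

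\begin{corollary}
\label{Corollary A5}
On the cubic surface of type $\mathbf{A}_5$ given by
\begin{equation*}
x_0 x_1 x_3 = x_1 x_2^2 - x_0^3 - x_1^3,
\end{equation*}
the number of $k$-points with $x_0 \neq 0$ and Weil height at most $B$ is asymptotic to $c B (\log B)^6$.
\end{corollary}

\begin{corollary}
\label{Corollary A7}
On the del Pezzo surface of degree two and type $\mathbf{A}_7$ given in $\mathbf{P}(1,1,1,2)$ by
\begin{equation*}
y^2 = (x_0 x_2 - x_1^2)^2 - x_0^4,
\end{equation*}
the number of $k$-points with $x_0 \neq 0$ for which $(x_0:x_1:x_2)$ has Weil height at most $B$ is asymptotic to $c B (\log B)^7$.
\end{corollary}

\section{Preliminaries}

Let $X$ be an additive conic bundle. Write $\mathbf{P}^1 \setminus T = \Spec K$, where $K$ is a quadratic \'etale algebra. We set $r=1$ if $K = k \times k$, and $r=0$ if $K$ is a field. We identify $T$ with the torus of elements of norm one of $K$, in such a way that for each homomorphism $\iota$ from $K$ to a field, the coordinate $\iota(t)$ vanishes at the point $\iota$ of $\Spec K$.

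Let $E$ be the closure of $T \times \{\infty\}$. Let $\mathcal{D}$ be the set of irreducible components over $k$ of $\pi^{-1}(\Spec K)$, and let $n = \# \mathcal{D}$. To each $D \in \mathcal{D}$ we attach
\begin{itemize}
\item its field of constants $K_D$, which is a $K$-algebra;
\item its multiplicity $m_D$ in the fibre;
\item the greatest common divisor $d_D$ of $m_D$ and of the $m_{D'}$ with $D'$ meeting $D$.
\end{itemize}
Let $M$ be the least common multiple of the $m_D$, and put $\delta = 1/(12M)$.

A geometric fibre of $\pi$ is a tree of smooth rational curves with normal crossings, and the section $E$ meets it transversally at a component of multiplicity one. The Galois action preserves the distance to $E$, so conjugate components are disjoint. We fix $D_0 \in \mathcal{D}$ meeting $E$. Then $m_{D_0} = 1$, and $F = K_{D_0}$ is a factor of $K$.

Write $\omega = \theta \wedge \D x$, where $\theta$ is an invariant form on $T$. We have
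\begin{equation*}
- \operatorname{div} \omega = 2E + \sum_{D \in \mathcal{D}} a_D D, \qquad a_D \geq 1.
\end{equation*}
Indeed, contracting $\omega$ with the regular vector field $\partial_x$ gives $-\theta$, which has a pole along every $D$. The group $\Pic X_{\bar{k}}$ is the quotient of the free group on the geometric boundary components by the character group $\widehat{T}$. Hence
\begin{equation}
\label{Picard}
L(s,\Pic X_{\bar{k}}) = \frac{\zeta_k(s)}{L(s,\widehat{T})} \prod_{D \in \mathcal{D}} \zeta_{K_D}(s), \qquad \nu := \rho - 1 = n - r \geq 1.
\end{equation}
The surface $X$ is rational over $k$, so it satisfies weak approximation and $\beta(X)=1$. Set $\tau_v = \int_{U(k_v)} H_v^{-1} |\omega|_v$. The other two constants in \eqref{Formula} are
\begin{align*}
\alpha(X) & = \frac1{\nu!} \int_{\operatorname{Eff}(X)^{\vee}} e^{\langle K_X, y \rangle} \, \D y, \\
\tau_H(X) & = \lim_{s \to 1} (s-1)^{\rho} L^S(s,\Pic X_{\bar{k}}) \prod_{v \in S} \tau_v \prod_{\fp \notin S} \frac{\tau_{\fp}}{L_{\fp}(1,\Pic X_{\bar{k}})}.
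\end{align*}

We assume that $S$ contains the infinite places and the places dividing $M$ or the discriminant of some $K_D$, and that the ring $\OO_{K,S}$ of $S$-integers of $K$ is principal. We also assume that all the geometric data, including the functions introduced in the proof of Lemma \ref{Lemma local}, have good reduction outside $S$, and that the metrics outside $S$ come from the resulting model. In particular,
\begin{equation}
\label{Good height}
H_{\fp}(t,x) = \max \{ 1, |x|_{\fp} \}^2 \qquad (\fp \notin S, \ t \in T(\OO_{\fp})).
\end{equation}

Let $\mathcal{P}$ be the set of $k$-homomorphisms $\fP : K \to k_{\fp}$ with $\fp \notin S$. We view them as primes of $K$ and we write $q = q_{\fP} = \N \fp$. If $t \in T(k_{\fp}) \setminus T(\OO_{\fp})$, then $\fp$ splits in $K$, and exactly one of the two primes $\fP$ above it satisfies $\ord_{\fP}(t) > 0$. For $v \in S$, we put $\|t\|_v = \max_{\iota} |\iota(t)|_v$, the maximum being over $\iota : K \to k_v$. If there is no such $\iota$, then $T(k_v)$ is compact and we put $\|t\|_v = 1$. Finally, $k_S = \prod_{v \in S} k_v$ and $\|t\| = \prod_{v \in S} \|t\|_v$.

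Given elements $\gamma_D \in K_D^{\times}$ which are units outside $S$, and a divisor $g$ of $M$, we define
\begin{equation*}
R_{D,g}(t,\fP) = \sum_{\substack{\iota : K_D \to k_{\fp} \\ \iota \text{ extends } \fP}} \# \left\{ y \in k_{\fp} : y^{\gcd(d_D,g)} = \iota(\gamma_D) \fP(t) \right\}.
\end{equation*}
This depends only on $t$ modulo $g$-th powers. If $d_D \mid \ord_{\fP}(t)$ and $g \mid g' \mid M$, then expressing the number of roots as a sum of power residue characters gives
\begin{equation}
\label{Average}
\int_{T(\OO_{\fp})} R_{D,g'}(t u^g,\fP) \, \D u = R_{D,g}(t,\fP),
\end{equation}
where $\D u$ is the Haar probability measure.

\begin{lemma}
\label{Lemma local}
The elements $\gamma_D$ can be chosen so that the following statements hold, uniformly for $0 \leq \sigma \leq 1/4$. For $v \in S$, the function $W_v$ is continuous and $W_v(t,\sigma) \ll \|t\|_v^{-\delta}$. For $\fP \in \mathcal{P}$ and $\ord_{\fP}(t) = m \geq 1$, the value $W_{\fp}(t,\sigma)$ depends only on $t$ modulo $T(\OO_{\fp})^M$, and
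\begin{equation}
\label{Local}
W_{\fp}(t,\sigma) = \sum_{m_D = m} \frac{R_{D,M}(t,\fP)}{q^{1 + a_D \sigma}} + O \left( q^{-5/4 - \delta m} \right).
\end{equation}
\end{lemma}

\begin{proof}
Let $y_D$ be a rational function vanishing to order one along $D$. As $D$ is a $K$-scheme, $t / y_D^{m_D}$ restricts to a non-zero rational function on $D$. Its order at a geometric point is congruent modulo $m_D$ to the multiplicity of the other fibre component through this point, or to $0$ if there is none. Since $D$ has genus zero, we can write
\begin{equation*}
(t/y_D^{m_D})|_D = \gamma_D^{-1} f_D^{d_D}, \qquad \gamma_D \in K_D^{\times}, \quad f_D \in k(D)^{\times}.
\end{equation*}
This defines $\gamma_D$. No prime factor of $m_D/d_D$ divides all the orders of $f_D$.

Put $z = \fP(t)$, and consider one of the $O(q)$ residue discs of $X(k_{\fp})$ above the point $z=0$. By Hensel's lemma, it has coordinates $y_1, y_2 \in \fp \OO_{\fp}$ in which
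\begin{equation*}
z = c y_1^{m_1} y_2^{m_2}, \qquad H_{\fp} = |y_1|^{-a_1} |y_2|^{-a_2}, \qquad |\omega| = H_{\fp} \, \D y_1 \D y_2,
\end{equation*}
where $c$ is a constant unit. Here $(m_1,a_1) = (m_D,a_D)$ for a component $D$ meeting the disc. The pair $(m_2,a_2)$ is $(m_{D'},a_{D'})$, $(0,2)$ or $(0,0)$, according as the disc also meets some $D'$, meets $E$, or meets no other boundary component. The contribution of the disc to $W_{\fp}(t,\sigma)$ is
\begin{equation}
\label{Disc}
\int \sum_{y_1 \, : \, c y_1^{m_1} y_2^{m_2} = z} |y_1|^{1 + a_1 \sigma} |y_2|^{a_2 \sigma} \, \D y_2.
\end{equation}
Scaling $y_1$ by a unit proves the invariance under $T(\OO_{\fp})^M$.

For the $O(1)$ discs meeting two components, \eqref{Disc} is $O(\sum q^{-n_1-n_2})$, the sum being over $n_1, n_2 \geq 1$ with $m_1 n_1 + m_2 n_2 = m$. This is $O(m q^{-\max\{2,m/M\}})$. For any other disc, \eqref{Disc} vanishes unless $m_1 \mid m$, and it is then $O(q^{-1-m/m_1})$. So the error term in \eqref{Local} absorbs all the discs except those which meet a single component $D$ with $m_D = m$.

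Let $z_0$ be the reduction of $z$ divided by the $m$-th power of a uniformizer. Up to $O(q^{-2})$, the discs on such a $D$ contribute $q^{-2-a_D\sigma}$ times the number of pairs $(b,\eta)$, with $b$ an $\mathbb{F}_q$-point of $D$ above $\fP$ and $\eta \in \mathbb{F}_q^{\times}$, such that
\begin{equation*}
\big( f_D(b) \eta^{m_D/d_D} \big)^{d_D} = \gamma_D z_0.
\end{equation*}
These pairs lie on $R_{D,M}(t,\fP)$ disjoint curves of the form $f_D(b) \eta^{m_D/d_D} = y$. Each of them is geometrically irreducible, so it has $q + O(q^{1/2})$ points by Weil's bound. This gives \eqref{Local}.

For $v \in S$, continuity follows from the compactness of $\mathbf{P}^1(k_v)$. A boundary fibre is covered by finitely many charts as above, in which the formulas hold up to bounded factors. In such a chart $|y_1 y_2| \ll |z|^{1/M}$, so $|y_1| \ll |z|^{1/(2M)} |y_2|^{-1/2}$. Thus \eqref{Disc} is $O(|z|^{1/(2M)})$.
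\end{proof}

For $g \mid M$, we now set
\begin{equation}
\label{Def Z}
Z_g = \left\{ t \in T(k) : y^{\gcd(d_D,g)} - \gamma_D t \text{ is reducible in } K_D[y] \text{ for some } D \right\}, \qquad Z = Z_M.
\end{equation}
The set $Z$ is thin by \cite[\S\S 3.2--3.3]{Serre}. Each $Z_g$ is a union of cosets of $T(k)^g$, and $Z_g \subset Z_{g'}$ whenever $g \mid g'$. By Capelli's theorem, $y^d - a$ is reducible only if $a$ is an $\ell$-th power for a prime $\ell \mid d$, or $4 \mid d$ and $-a/4$ is a fourth power. Therefore
\begin{equation}
\label{Capelli}
\text{for each $t \in Z$, some prime $\ell \mid M$ divides $\ord_{\fP}(t)$ for all $\fP \in \mathcal{P}$.}
\end{equation}

We also need three facts about prime ideals. The first is the Brun--Titchmarsh inequality for ray classes, which is a special case of a theorem of Thorner and Zaman \cite[Theorem 1.1]{TZ}.

\begin{lemma}
\label{Lemma BT}
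For each number field there is a constant $C$ with the following property. Let $G$ be a quotient of the ray class group modulo $\fq$, and let $x \geq (2 \N \fq)^C$. Then each class of $G$ contains at most $C x / (\# G \log x)$ prime ideals of norm at most $x$.
\end{lemma}

The second rests on a positivity argument of Stark \cite{Stark}.

\begin{lemma}
\label{Lemma Stark}
Let $3 \leq y \leq y'$, and let $L$ be a number field of bounded degree whose discriminant satisfies $\log |\Delta_L| \ll \log y$. Then
\begin{equation*}
\sum_{y < \N \fq \leq y'} \frac1{\N \fq} \leq \log \frac{\log y'}{\log y} + O(1),
\end{equation*}
where $\fq$ runs over the prime ideals of $L$.
\end{lemma}

\begin{proof}
Discarding the zeros in the logarithmic derivative of the Hadamard product gives
\begin{equation*}
- \frac{\zeta_L'}{\zeta_L}(1+u) \leq \frac1{u} + \frac1{2} \log |\Delta_L| + O(1) \qquad (0 < u \leq 1).
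\end{equation*}
We integrate this between $1/\log y'$ and $1/\log y$. As the degree is bounded, we also have $\log \zeta_L(1 + 1/\log y) = \sum_{\N \fq \leq y} 1/\N \fq + O(1)$, and likewise for $y'$.
\end{proof}

The third says that few Hecke characters are biased at large primes. Its proof uses the duality argument of Hal\'asz and Montgomery. Let $\mathcal{X}$ be the group of unitary Hecke characters of $F$ which are trivial on the diagonal subgroup $\mathbb{R}_{>0}$. For $\chi \in \mathcal{X}$ of conductor $\mathfrak{f}$, we put $Q(\chi) = (1 + |\chi_{\infty}|) \N \mathfrak{f}$, where $|\chi_{\infty}|$ is a norm of the differential of the archimedean component.

\begin{lemma}
\label{Lemma Hecke}
Fix $0 < \varepsilon < 1$ and $a, A \geq 1$. Let $\sigma > 0$ be small, let $y = \exp(\sigma^{-\varepsilon})$, let $\xi$ be real with $|\xi| \leq \sigma^{-A}$, and set
\begin{equation*}
P(\chi,\xi) = \sum_{\N \fq > y} \frac{\chi(\fq)}{\N \fq^{1 + a \sigma + i \xi}},
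\end{equation*}
where $\fq$ runs over the prime ideals of $F$. Then the sum of $Q(\chi)^{-1/3}$ over the non-trivial $\chi \in \mathcal{X}$ with $Q(\chi) \leq \exp(\sigma^{-2})$ and $|P(\chi,\xi)| > \sigma^A$ is $O(\sigma^A)$.
\end{lemma}

\begin{proof}
Let $2 \leq Q \leq \exp(\sigma^{-2})$, and let $\mathcal{N}(Q)$ be the number of characters as in the statement with $Q(\chi) \leq Q$. The Siegel--Walfisz theorem for Hecke characters (see \cite{Mitsui} and \cite[Chapter 5]{IK}) gives
\begin{equation*}
\sum_{\N \fq \leq x} \chi(\fq) \ll x (\log x)^{-A'} \qquad \big( \chi \neq 1, \ Q(\chi) \leq (\log x)^{A'} \big)
\end{equation*}
for any fixed $A'$. By partial summation, $\mathcal{N}(Q) = 0$ for $Q \leq \sigma^{-36(A+2)}$.

There are constants $C, \eta > 0$ such that $\mathcal{X}$ has $O(Q^C)$ elements with $Q(\chi) \leq Q$, and such that any two distinct ones satisfy
\begin{equation*}
\sum_{\N \fn > x} \frac{\chi(\fn) \overline{\chi'(\fn)}}{\N \fn^{1+\sigma}} \ll Q^C x^{-\eta}.
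\end{equation*}
The last estimate follows from the convexity bound. Let $j = \lceil 2 C \log Q / (\eta \log y) \rceil$, so that $j \leq \sigma^{-2}$. We have
\begin{equation*}
P(\chi,\xi)^j = \sum_{\N \fn > y^j} \frac{c_{\fn} \chi(\fn)}{\N \fn^{1+\sigma}},
\end{equation*}
with coefficients $|c_{\fn}| \leq j!$ independent of $\chi$. We sum the absolute value of this expression over our characters, exchange the summations and apply the Cauchy--Schwarz inequality in $\fn$. This gives
\begin{equation*}
\mathcal{N}(Q)^2 \sigma^{2Aj} \ll j!^2 \sigma^{-1} \left( \mathcal{N}(Q) \sigma^{-1} + \mathcal{N}(Q)^2 Q^{-C} \right) \ll j!^2 \sigma^{-2} \mathcal{N}(Q).
\end{equation*}
Since $\log(1/\sigma) = o(\log y)$, we get $\mathcal{N}(Q) \ll \sigma^{-(2A+6)j} \ll \sigma^{-2A-6} Q^{1/4}$. The lemma follows on summing over dyadic $Q > \sigma^{-36(A+2)}$.
\end{proof}

\section{Proofs}

\subsection{Proof of Proposition \ref{Proposition}}

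\label{Section Proposition}

Fix $i \in \{0,1\}$. For $\fp \notin S$, let $w_{\fp}(t) = 1$ if $t \in T(\OO_{\fp})$, and $w_{\fp}(t) = (1+1/q)^{-i} W_{\fp}(t,\sigma)$ otherwise. The estimate \eqref{Local} remains valid for $w_{\fp}$. With $w = \prod_{\fp \notin S} w_{\fp}$ and $W_S = \prod_{v \in S} W_v$, we have
\begin{equation*}
\mathcal{Z}_i(\sigma) = \sum_{t \in T(k) \setminus Z} W_S(t,\sigma) w(t).
\end{equation*}
Let $J$ be a large fixed integer, and let $y_j = \exp(\sigma^{-j/J})$ for $0 \leq j \leq J$. In this section, implied constants may depend on $J$, but the constants denoted by $C$ do not.

For $q > y_1$, let $w_{\fp}^{\flat}$ be obtained from $w_{\fp}$ by subtracting the term $D = D_0$ of \eqref{Local}. This term equals $q^{-1-a_{D_0}\sigma}$ if $\ord_{\fP}(t) = 1$ for a prime $\fP$ of $F$ above $\fp$, and it is zero otherwise. For $q \leq y_1$, let $w_{\fp}^{\flat} = w_{\fp}$. We put $w^{\flat} = \prod_{\fp \notin S} w^{\flat}_{\fp}$. Lemma \ref{Lemma local} gives
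\begin{equation}
\label{Trivial}
|w_{\fp}(t)|, \ |w_{\fp}^{\flat}(t)| \leq C q^{-1-\sigma} 2^{-\delta m} \qquad (\ord_{\fP}(t) = m \geq 1).
\end{equation}
By \eqref{Capelli}, $w$ and $w^{\flat}$ agree on $Z$. So for every smooth compactly supported function $f$ on $T(k_S)$,
\begin{equation}
\label{Splitting}
\sum_{t \in T(k) \setminus Z} f(t) w(t) = \sum_{t \in T(k)} f(t) \big( w(t) - w^{\flat}(t) \big) + \sum_{t \in T(k) \setminus Z} f(t) w^{\flat}(t).
\end{equation}

\subsubsection*{The second sum}

Let $\Omega \subset T(k_S)$ be compact. We claim that, uniformly in $t^{\ast} \in T(k_S)$,
\begin{equation}
\label{Upper bound}
\sum_{\substack{t \in T(k) \setminus Z \\ t \in t^{\ast} \Omega}} |w^{\flat}(t)| \ll \sigma^{1 - \nu - C/J}.
\end{equation}

For $\fP \in \mathcal{P}$, choose a generator $b \in K^{\times}$ of $\fP$ in $\OO_{K,S}$, and put $\varpi_{\fP} = b/\bar{b} \in T(k)$. We extend this notation multiplicatively. Every $t \in T(k)$ can be written as $t = u \varpi_{\fa}$, where $u \in \Gamma = T(\OO_S)$ and $\fa$ is the product of the $\fP^{m}$ with $m = \ord_{\fP}(t) > 0$.

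The group $\Gamma$ is discrete in $T(k_S)$. So the condition $t \in t^{\ast} \Omega$ leaves $O(1)$ choices of $u$ for each $\fa$. When $r=1$, this condition and the product formula also imply
\begin{equation}
\label{Norm}
\sum_{\fP^m \| \fa} \pm m \log q_{\fP} = c(t^{\ast}) + O(1),
\end{equation}
where the sign depends on the factor of $K$ to which $\fP$ belongs. We retain only these two consequences.

Let $\Lambda = \sigma^{-1/(2J)}$. By \eqref{Trivial} and Rankin's trick, the ideals $\fa$ with more than $\Lambda$ distinct prime factors contribute $O(\sigma^{-C} 2^{-\Lambda})$. When we insert \eqref{Local} at the primes with $q > y_1$ and expand the product, the terms containing an error term contribute $O(\sigma^{-C} y_1^{-1/4})$. Both quantities are negligible.

Split $\mathcal{P}$ into the sets
\begin{equation*}
\mathcal{P}_0 = \{ q \leq y_1 \}, \qquad \mathcal{P}_j = \{ y_j < q \leq y_{j+1} \} \quad (1 \leq j < J), \qquad \mathcal{P}_J = \{ q > y_J \},
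\end{equation*}
and factor $\fa = \fa_0 \cdots \fa_J$ accordingly. Mertens' theorem gives, for every $j$,
\begin{equation}
\label{Window}
\sum_{\fa_j} \ \prod_{\fP^m \| \fa_j} C q^{-1-\sigma} 2^{-\delta m} \ll \sigma^{-C/J}.
\end{equation}
As $\nu \geq 1$, this disposes of the case $\fa = \fa_0$. Otherwise, let $h \geq 1$ be the largest index with $\fa_h \neq 1$. Let $g_j$ be the greatest common divisor of $M$ and of the exponents occurring in $\fa_j \cdots \fa_h$, so that
\begin{equation*}
g_0 \mid g_1 \mid \cdots \mid g_{h+1} = M.
\end{equation*}
There are $O(1)$ possibilities for $h$, for the sequence $(g_j)$ and for the class of $u$ modulo $\Gamma^M$. We fix them, together with a representative $u$ of this class, and we write $t_j = u \varpi_{\fa_0 \cdots \fa_j}$.

An index $j \in [1,h]$ is called \emph{critical} if $j = h$ or $g_j \neq g_{j+1}$. An index $j \in [2,h]$ is called \emph{regular} if none of $j-1$, $j$, $j+1$ is critical. The number of indices in $[0,h]$ which are not regular is bounded in terms of $M$ alone. For $\fP \in \mathcal{P}_l$, we put
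\begin{equation*}
\lambda_g(t,\fP^m) =
\begin{cases}
\displaystyle \frac1{q} \sum_{D \neq D_0, \ m_D = m} R_{D,g}(t,\fP) & \text{if $l$ is regular}, \\
C q^{-1-\sigma} 2^{-\delta m} & \text{otherwise}.
\end{cases}
\end{equation*}
For $0 \leq j \leq h$, we define
\begin{equation*}
\Sigma_j = \sum_{\substack{\fa_0, \dots, \fa_j \\ t_j \notin Z_{g_{j+1}}}} \ \prod_{\fP^m \| \fa_0 \cdots \fa_j} \lambda_{g_{j+1}}(t_j,\fP^m).
\end{equation*}
Here each $\fa_l$ is supported on at most $\Lambda$ primes of $\mathcal{P}_l$, no two of them conjugate, and the greatest common divisor of its exponents and of $g_{l+1}$ is $g_l$. In $\Sigma_h$ we also require $\fa_h \neq 1$, as well as \eqref{Norm} if $r=1$. It suffices to bound $\Sigma_h$.

We have $\Sigma_0 \ll \sigma^{-C/J}$, and we now compare $\Sigma_j$ with $\Sigma_{j-1}$. The quotient $t_j/t_{j-1}$ is a $g_j$-th power, so $t_j \notin Z_{g_{j+1}}$ implies $t_{j-1} \notin Z_{g_j}$. We fix $\fa_0, \dots, \fa_{j-1}$ with this property and we sum over $\fa_j$.

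Assume first that $j$ is not critical, and let $g = g_j = g_{j+1}$. In the factors at the primes dividing $\fa_0 \cdots \fa_{j-1}$, we may replace $t_j$ by $t_{j-1}$. If $j$ is not regular, \eqref{Window} then yields
\begin{equation}
\label{Step 1}
\Sigma_j \ll \sigma^{-C/J} \Sigma_{j-1}.
\end{equation}
If $j$ is regular, we also have $g_{j-1} = g$. Thus $t_j$ and $t_{j-2}$ agree modulo $g$-th powers, and $t_{j-2} \notin Z_g$. Hence
\begin{equation*}
L_D = K_D[y] / \big( y^{\gcd(d_D,g)} - \gamma_D t_{j-2} \big)
\end{equation*}
is a field. It has bounded degree, and it is unramified over $k$ outside $S$ and the primes below $\fa_0 \cdots \fa_{j-2}$. So $\log |\Delta_{L_D}| \ll \Lambda \log y_{j-1} \leq \log y_j$. Moreover, $\sum_{\fP \mid \fp} R_{D,g}(t_{j-2},\fP)$ is the number of primes of $L_D$ of degree one over $\fp$. By Lemma \ref{Lemma Stark}, the sum over $\fa_j$ is at most
\begin{equation*}
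\exp \bigg( \sum_{D \neq D_0} \sum_{\fP \in \mathcal{P}_j} \frac{R_{D,g}(t_{j-2},\fP)}{q} \bigg) \ll \left( \frac{\log y_{j+1}}{\log y_j} \right)^{n-1}.
\end{equation*}
For regular $j$, we therefore have
\begin{equation}
\label{Step 2}
\Sigma_j \ll \sigma^{-(n-1)/J} \Sigma_{j-1}.
\end{equation}

Assume now that $j$ is critical. Let $\fq$ be the product of the primes of $k$ below those $\fa_l$ for which $l < j$ is regular. These indices satisfy $l \leq j-2$, so $\log \N \fq \ll \Lambda \log y_{j-1} = o(\log y_j)$. Set
\begin{equation*}
G = \prod_{\fp \mid \fq} T(\OO_{\fp}) / T(\OO_{\fp})^M.
\end{equation*}
By the Chinese remainder theorem, the map $b \mapsto b/\bar{b}$ induces a surjection from the ray class group modulo $\fq$ of any factor of $K$ onto the quotient of $G$ by the image of $\Gamma$. This image has bounded order. Lemma \ref{Lemma BT} thus shows that, for all $z \in G$ and $x > 0$,
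\begin{equation}
\label{Classes}
\sum_{\substack{\fP \in \mathcal{P}_j \\ \varpi_{\fP} \mapsto z}} \frac1{q^{1+\sigma}} \ll \frac{\log(1/\sigma)}{\# G},
\qquad
\sum_{\substack{\fP \in \mathcal{P}_j, \ q \asymp x \\ \varpi_{\fP} \mapsto z}} \frac1{q^{1+\sigma}} \ll \frac{\sigma^{j/J}}{\# G}.
\end{equation}

We can write $\fa_j = \fP_1^{m_1} \cdots \fP_s^{m_s} \mathfrak{b}$ with pairwise coprime factors, where $1 \leq s \leq M$, where $\gcd(g_{j+1},m_1,\dots,m_s) = g_j$, and where $\mathfrak{b}$ is a $g_j$-th power. Fix $s$, the exponents and $\mathfrak{b}$. The product of the factors at the primes dividing $\fa_0 \cdots \fa_{j-1}$ is a non-negative function of the image of $\varpi_{\fa_j}$ in $G/G^{g_{j+1}}$. If $z_1, \dots, z_s$ are independent and uniformly distributed in $G$, then $z_1^{m_1} \cdots z_s^{m_s} \varpi_{\mathfrak{b}}$ is uniformly distributed in $G^{g_j}/G^{g_{j+1}}$. By \eqref{Average}, the corresponding mean value of our function is
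\begin{equation*}
\prod_{\fP^m \| \fa_0 \cdots \fa_{j-1}} \lambda_{g_j}(t_{j-1},\fP^m),
\end{equation*}
which is the summand of $\Sigma_{j-1}$.

We sum over $\fP_1, \dots, \fP_s$ class by class, using the first bound in \eqref{Classes}. The sums over the exponents converge, and the sum over $\mathfrak{b}$ is covered by \eqref{Window}. This gives \eqref{Step 1} once more. If $j = h$ and $r=1$, then \eqref{Norm} determines $q_{\fP_1}$ up to a bounded factor once the other variables are fixed, so we can use the second bound in \eqref{Classes} for $\fP_1$. For either value of $r$, we obtain
\begin{equation}
\label{Step 3}
\Sigma_h \ll \sigma^{rh/J - C/J} \Sigma_{h-1}.
\end{equation}

The number of uses of \eqref{Step 1} is bounded independently of $J$, and \eqref{Step 2} is used at most $h$ times. Together with \eqref{Step 3}, this gives
\begin{equation*}
\Sigma_h \ll \sigma^{-(n-1-r)h/J - C/J}.
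\end{equation*}
Since $n-1-r = \nu - 1 \geq 0$ and $h \leq J$, the claim \eqref{Upper bound} follows. We now fix $J$ so large that its right-hand side is at most $\sigma^{1/2-\nu}$.

\subsubsection*{The first sum}

Let $\A$ be the ring of adeles of $k$. We equip $T(\A)$ with the product of the measures $|\theta|_v$ for $v \in S$ and $L_{\fp}(1,\widehat{T}) |\theta|_{\fp}$ for $\fp \notin S$. The latter give mass one to $T(\OO_{\fp})$. The Tamagawa number of $T$ is $2^{1-r}$ by \cite{Ono}, so the maximal compact subgroup of $T(\A)/T(k)$ has volume
\begin{equation*}
\mathcal{V} = 2^{1-r} \lim_{s \to 1} (s-1)^r L^S(s,\widehat{T}).
\end{equation*}

If $r=1$, we identify $T$ with $\Gm$ through the factor $F$. The characters of $T(\A)/T(k)$ are then the $\chi |\cdot|^{i\xi}$ with $\chi \in \mathcal{X}$ and $\xi \in \mathbb{R}$. If $r=0$, composition with $b \mapsto b/\bar{b}$ identifies the characters with a subgroup of $\mathcal{X}$. In this case we take $\xi = 0$, and $\int \D \xi / 2\pi$ means evaluation at $0$.

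Let $w^{\ast} \in \{ w, w^{\flat} \}$. The Fourier transform of $w^{\ast}_{\fp}$ is $1 + O(q^{-1-\sigma})$ at an unramified character. At a ramified character it is $O(q^{-1-\sigma})$, and it vanishes unless $\fp$ splits and the character is trivial on $T(\OO_{\fp})^M$. This leaves at most $M$ possible restrictions to $T(\OO_{\fp})$, each contributing a factor at most $q^2$ to $Q(\chi)$. Furthermore, $\widehat{f}(\chi,\xi)$ decays rapidly in $|\chi_{\infty}| + |\xi|$, and vanishes unless the conductor of $\chi$ above $S$ is bounded. It follows that
\begin{gather}
\label{Pointwise}
\widehat{f} \, \widehat{w^{\ast}}(\chi,\xi) \ll \sigma^{-C} Q(\chi)^{-1/3} (1+|\xi|)^{-2}, \\
\label{Total}
\sum_{\chi} \int \big| \widehat{f} \, \widehat{w^{\ast}}(\chi,\xi) \big| \, Q(\chi)^{\sigma/4} (1+|\xi|) \, \frac{\D \xi}{2\pi} \ll \sigma^{-C}.
\end{gather}
By \eqref{Trivial}, the continuous function $f w^{\ast}$ is integrable, and its sum over the translates by $T(k)$ converges locally uniformly. So Poisson summation applies, and the first sum on the right of \eqref{Splitting} equals
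\begin{equation}
\label{Poisson}
\frac1{\mathcal{V}} \sum_{\chi} \int \widehat{f}(\chi,\xi) \big( \widehat{w}(\chi,\xi) - \widehat{w^{\flat}}(\chi,\xi) \big) \frac{\D \xi}{2\pi}.
\end{equation}

The transforms of $w_{\fp}$ and $w^{\flat}_{\fp}$ are equal if $\chi$ is ramified at $\fp$ or if $q \leq y_1$. Otherwise, they differ by the sum of $\chi(\fP) q^{-1-a_{D_0}\sigma-i\xi}$ over the primes $\fP \in \mathcal{P}$ of $F$ above $\fp$. Hence
\begin{equation}
\label{Ratio}
\widehat{w}(\chi,\xi) = \widehat{w^{\flat}}(\chi,\xi) \exp \big( P(\chi,\xi) + O(y_1^{-1/2}) \big),
\end{equation}
where $P$ is as in Lemma \ref{Lemma Hecke}, with $a = a_{D_0}$ and $\varepsilon = 1/J$.

Let $A$ be large. By \eqref{Total}, the part of \eqref{Poisson} in which $Q(\chi) > \exp(\sigma^{-2})$ or $|\xi| > \sigma^{-A}$ is $O(\sigma^{A-C})$. By \eqref{Total} and \eqref{Ratio}, so is the part in which $\chi \neq 1$ and $|P(\chi,\xi)| \leq \sigma^A$. The remaining terms with $\chi \neq 1$ satisfy the same bound, by \eqref{Pointwise} and Lemma \ref{Lemma Hecke}. The non-trivial characters therefore contribute $O(1)$ in total.

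For $\chi = 1$, we use \eqref{Local} and the case $g=1$ of \eqref{Average}. The number $R_{D,1}(t,\fP)$ counts the primes of $K_D$ of degree one over $\fP$, so
\begin{equation*}
\widehat{w}(1,\xi) = \Psi(\sigma,\xi) \prod_{D \in \mathcal{D}} \zeta^S_{K_D}(1 + a_D \sigma + i \epsilon_D m_D \xi).
\end{equation*}
Here $\epsilon_D = 1$ if $D$ lies in the same fibre as $D_0$, and $\epsilon_D = -1$ otherwise. The function $\Psi$ is an Euler product with factors $1 + O(q^{-5/4})$, so it is continuous and bounded on $[0,1/4] \times \mathbb{R}$. Each zeta factor is
\begin{equation*}
O \big( (\sigma + |\xi|)^{-1} + \log(2+|\xi|) \big).
\end{equation*}
By \eqref{Ratio} and Mertens' theorem, passing from $w$ to $w^{\flat}$ replaces the factor attached to $D_0$ by $O(\log y_1)$. So $\widehat{w^{\flat}}(1,\xi)$ contributes $O(\sigma^{1-\nu-1/J} \log(1/\sigma))$ to \eqref{Poisson}.

In the remaining term, when $r=1$, we substitute $\xi = \sigma u$ and use dominated convergence, noting that $n \geq 2$. Recalling \eqref{Splitting} and \eqref{Upper bound}, we arrive at
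\begin{equation}
\label{Test}
\lim_{\sigma \to 0^+} \sigma^{\nu} \sum_{t \in T(k) \setminus Z} f(t) w(t) = \frac{I \, \Psi(0,0)}{\mathcal{V}} \prod_{D \in \mathcal{D}} \Res_{s=1} \zeta^S_{K_D}(s) \int_{T(k_S)} f,
\end{equation}
where
\begin{equation*}
I = \int \prod_{D \in \mathcal{D}} \frac1{a_D + i \epsilon_D m_D u} \, \frac{\D u}{2\pi}.
\end{equation*}

Translating $f$ does not change $|\widehat{f}|$, and \eqref{Upper bound} is uniform in $t^{\ast}$. The argument therefore also shows that the sum of $w(t)$ over the $t \notin Z$ lying in $t^{\ast} \Omega$ is $O(\sigma^{-\nu})$, uniformly in $t^{\ast}$. By Lemma \ref{Lemma local}, the terms with $\|t\| > R$ then contribute $O(R^{-\delta/2} \sigma^{-\nu})$ to $\mathcal{Z}_i(\sigma)$. On compact sets, $W_S(\cdot,\sigma)$ tends uniformly to the continuous function $W_S(\cdot,0)$, and $w \geq 0$. Approximating from above and below by smooth functions, we conclude that $c_i$ exists. It is given by the right-hand side of \eqref{Test} with $\int f$ replaced by $\int W_S(\cdot,0) = \prod_{v \in S} \tau_v$.

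\subsubsection*{The constant}

Let $i=1$ and $\sigma = 0$. By \eqref{Good height}, we have $W_{\fp}(t,0) = 1 + 1/q$ on $T(\OO_{\fp})$. So the integral of $w_{\fp}$ is $(1+1/q)^{-1} L_{\fp}(1,\widehat{T}) \tau_{\fp}$, and \eqref{Picard} gives
\begin{equation*}
\Psi(0,0) = \zeta_k^S(2) \prod_{\fp \notin S} \frac{\tau_{\fp}}{L_{\fp}(1,\Pic X_{\bar{k}})}.
\end{equation*}
A second use of \eqref{Picard} shows that $\kappa c_1 = 2^{r-2} I \, \tau_H(X)$.

Every non-empty complete linear system on $X$ contains a $\Ga$-invariant divisor, and such a divisor is supported on $E$ and on fibres. Thus $E$ and the $D \in \mathcal{D}$ generate the effective cone. They generate a subgroup of index $\# \Pic T = 2^{1-r}$ in $\Pic X$. They are independent if $r=0$, and they satisfy the single primitive relation $\sum \epsilon_D m_D D = 0$ if $r=1$. Using Fourier inversion in the latter case, we find
\begin{equation*}
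\nu! \, \alpha(X) = 2^{r-1} \cdot \frac1{2} \cdot I,
\end{equation*}
where the factor $1/2$ comes from $E$. This proves Proposition \ref{Proposition}.

\subsection{Proof of Theorem \ref{Theorem bundle}}

For $t \in T(k)$, let $\mathbf{1}_t$ be the indicator function of the compact set $\{ x \in \A : H(t,x) \leq B \}$. We begin by estimating
\begin{equation*}
V(B) = \sum_{t \in T(k) \setminus Z} \int_{\A} \mathbf{1}_t(x) \, \D x.
\end{equation*}
Consider the function $h_t = \prod_{v \in S_t} H_v(t,\cdot)$ on $\prod_{v \in S_t} k_v$. Since all the $a_D$ are positive, we have $h_t \gg \prod_{\fp \in S_t \setminus S} q$. In particular, $\# S_t = o(\log B)$ whenever $h_t$ takes a value at most $B$. The non-decreasing function
\begin{equation*}
\Theta_i(B) = \sum_{t \in T(k) \setminus Z} \ \prod_{\fp \in S_t \setminus S} \left( 1 + \frac1{q} \right)^{-i} \int_{h_t \leq B} \frac{\D x}{h_t(x)}
\end{equation*}
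satisfies $\int B^{-\sigma} \D \Theta_i(B) = \mathcal{Z}_i(\sigma)$. Proposition \ref{Proposition} and Karamata's Tauberian theorem give
\begin{equation}
\label{Karamata}
\Theta_i(B) = \left( \frac{c_i}{\nu!} + o(1) \right) (\log B)^{\nu}.
\end{equation}

We sort the components of $x$ outside $S_t$ according to their denominator ideal $\fe$. By \eqref{Good height},
\begin{equation*}
\int_{\A} \mathbf{1}_t(x) \, \D x = \int_{h_t \leq B} \Phi_t \big( (B/h_t(x))^{1/2} \big) \, \D x, \qquad \Phi_t(y) = \sum_{\substack{\N \fe \leq y \\ \fe \text{ prime to } S_t}} \varphi(\fe).
\end{equation*}
M\"obius inversion and the classical count of ideals give $\Phi_t(y) \ll y^2$ and, for some $\eta > 0$,
\begin{equation*}
\Phi_t(y) = \kappa y^2 \prod_{\fp \in S_t \setminus S} \left( 1 + \frac1{q} \right)^{-1} + O \big( C^{\# S_t} y^{2-\eta} \big).
\end{equation*}
Fix $\varepsilon > 0$. The range $h_t \leq B^{1-\varepsilon}$ contributes $(\kappa + o(1)) B \Theta_1(B^{1-\varepsilon})$ to $V(B)$, and the rest contributes $O(B (\Theta_0(B) - \Theta_0(B^{1-\varepsilon})))$. We insert \eqref{Karamata} and let $\varepsilon$ tend to zero. This gives
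\begin{equation}
\label{Volume}
V(B) \sim \alpha(X) \beta(X) \tau_H(X) \, B (\log B)^{\nu}.
\end{equation}
The same splitting shows that
\begin{equation}
\label{Small}
\sum_{t \in T(k) \setminus Z} \int_{h_t \leq B} \left( \frac{B}{h_t(x)} \right)^{1/2} \D x = o \big( B (\log B)^{\nu} \big).
\end{equation}

We now pass from volumes to points. As $\omega$ is $\Ga$-invariant, the quotient $H_v(t,x+u)/H_v(t,x)$ extends to a continuous function on $k_v \times X(k_v)$. It equals $1$ if $u=0$, and also if $v \notin S$ and $u$ is integral. Given $\varepsilon > 0$, we can therefore find a smooth compactly supported function $f \geq 0$ on $k_S$, of integral one, such that translation by an element of its support changes $\log H$ by at most $\varepsilon$. Then
\begin{equation}
\label{Sandwich}
N(\mathcal{U};e^{-\varepsilon}B) \leq \sum_{t \in T(k) \setminus Z} \ \sum_{x \in k} (\mathbf{1}_t \ast f)(x) \leq N(\mathcal{U};e^{\varepsilon}B).
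\end{equation}
The function $\mathbf{1}_t \ast f$ is smooth, compactly supported and invariant under $\prod_{\fp \notin S} \OO_{\fp}$. By Poisson summation, the middle term of \eqref{Sandwich} is
\begin{equation*}
\sum_{a \in \OO_S} \widehat{f}(a) \sum_{t \in T(k) \setminus Z} \widehat{\mathbf{1}_t}(a).
\end{equation*}
The inner sum equals $V(B)$ for $a=0$, and it is always at most $V(B)$ in absolute value. For $a \neq 0$, the integral of the additive character over the set with denominator $\fe$ is a Ramanujan sum, whose absolute value is at most $\N(a \OO_S)$. So \eqref{Small} shows that the inner sum is $o(V(B))$ for each fixed $a \neq 0$. Since $\sum_a |\widehat{f}(a)|$ converges, the middle term of \eqref{Sandwich} is asymptotic to $V(B)$. Theorem \ref{Theorem bundle} follows from \eqref{Volume}, as $\varepsilon$ is arbitrary.

\subsection{Proof of Theorem \ref{Theorem dP}}

We first give a criterion under which the set $Z$ need not be removed.

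\begin{lemma}
\label{Lemma thin}
Let $X$ be an additive conic bundle. Assume that for each prime $\ell \mid M$, one of the following conditions holds.
\begin{enumerate}
\item We have $\sum_{\ell \mid m_D} d_D < \nu$.
\item We have $r=1$, and all the $D$ with $\ell \mid m_D$ lie in the same fibre.
\end{enumerate}
Then \eqref{Formula} holds for $\mathcal{U} = U(k)$.
\end{lemma}

\begin{proof}
Take $i=0$ and $\sigma = 1/\log B$. We apply the first inequality of \eqref{Sandwich} to the fibres above $Z$, bound $|\widehat{\mathbf{1}_t}(a)|$ by $\widehat{\mathbf{1}_t}(0)$, and use $\Phi_t(y) \ll y^2$. The number of points of height at most $B$ on these fibres is then
\begin{equation*}
\ll B \sum_{t \in Z} \|t\|^{-\delta} w(t).
\end{equation*}
By \eqref{Capelli}, it is enough to sum over the $t = u \varpi_{\fa}$ for which $\fa$ is an $\ell$-th power, for each prime $\ell \mid M$. As $\Gamma$ is discrete, we have $\sum_{u \in \Gamma} \| u \varpi_{\fa} \|^{-\delta/2} \ll 1$, uniformly in $\fa$.

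In the first case, \eqref{Local} and the inequality $R_{D,M} \leq d_D R_{D,1}$ show that the sum is
\begin{equation*}
\ll \prod_{\ell \mid m_D} \zeta_{K_D}(1+\sigma)^{d_D} = o(\sigma^{-\nu}).
\end{equation*}
In the second case, choose the coordinate $t$ on $T = \Gm$ so that it vanishes on the fibre in question, and insert the factor $1 = \prod_v |t|_v^{\delta/2}$. The places of $S$ cost at most $\|t\|^{\delta/2}$. At a prime where $t$ has order $m>0$, we gain $q^{-\delta m/2}$. At a prime where $t$ has order $-m<0$, we lose $q^{\delta m/2}$, but only the error term of \eqref{Local} is present. The resulting Euler product converges, so the sum is $O(1)$.
\end{proof}

Now let $X$ be as in Theorem \ref{Theorem dP}. We have $K_X^2 \geq 2$ by \cite[Corollary 1.1]{CP}. If $K_X^2 \geq 8$, then $X$ is the Hirzebruch surface $\mathbf{F}_1$ or $\mathbf{F}_2$, and the result is contained in \cite{BT}. We may thus assume that $2 \leq K_X^2 \leq 7$.

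The unipotent radical of $\Aut(X)$ is defined over $k$, so $\Ga$ acts non-trivially on $X$ over $k$. The field of invariants is the function field of a curve of genus zero, and this curve has a rational point because $X$ does. Let $X' \to X$ be the minimal sequence of blow-ups on which the quotient map becomes a morphism $\pi : X' \to \mathbf{P}^1$. The action lifts to $X'$. The generic fibre of $\pi$ is a projective line with a unique fixed point, whose closure is a section $E$.

The vector field of the action is tangent to the fibres and vanishes to order two along $E$. Its leading coefficient is a non-zero section of the conormal bundle of $E$, which has degree $-E^2$. This section vanishes wherever the fibre component meeting $E$ is pointwise fixed. This happens for every singular fibre, since the component then contains two fixed points. So all but at most $-E^2$ geometric fibres are smooth and carry a non-trivial action. Over an affine open set $T$ avoiding the other fibres, $\pi^{-1}(T) \setminus E$ is a $\Ga$-torsor, and is therefore trivial.

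\subsubsection*{The case $X' = X$}

Here $-E^2 \leq 2$, so $X$ is an additive conic bundle. The negative curves are $\Ga$-invariant, so they lie in $X \setminus U$. Any other component of $X \setminus U$ is a smooth rational curve of anticanonical degree at least two, and it carries $O(B)$ points of height at most $B$. It remains to check the hypothesis of Lemma \ref{Lemma thin}. This is immediate unless both boundary fibres are non-reduced.

A singular geometric fibre arises from a smooth one by successive blow-ups, and no centre can lie on a $(-2)$-curve. The result is non-reduced only if the second centre is the node. Each later centre then lies on the unique $(-1)$-curve of the fibre and on no other component. So a non-reduced fibre with $s$ components consists of two components of multiplicity one, both meeting the first term of a chain of $s-2$ components of multiplicity two. One of the former meets $E$, so every component is defined over the field of definition of the fibre. The sum of the $d_D$ along the chain is $1 + 2(s-3) = 2s-5$.

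The two fibres have $10 - K_X^2 \leq 8$ geometric components in total. If $r=1$, then $n \leq 8$ and
\begin{equation*}
\sum_{2 \mid m_D} d_D = 2n - 10 < n - 1 = \nu.
\end{equation*}
If $r=0$, then $n \leq 4$ and the same sum equals $2n-5 < n = \nu$. Lemma \ref{Lemma thin} applies in both cases.

\subsubsection*{The case $X' \neq X$}

We show that $X$ is then an equivariant compactification of $\Ga^2$. By minimality, the last exceptional curve dominates $\mathbf{P}^1$. It is also invariant, so it equals $E$, and $E^2 = -1$. We may therefore take $T = \mathbf{A}^1$, and the other exceptional curves lie in the fibre at infinity. Thus $X$ contains the affine plane with coordinates $(t,x)$, the action is generated by $\partial_x$, and $t$ has a pole along every component of the reduced divisor $\Delta = X \setminus \mathbf{A}^2$. Since $E$ has positive discrepancy, the closure in $X$ of a general orbit has anticanonical degree $l \geq 3$.

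The geometric components of $\Delta$ form a basis of $\Pic X_{\bar{k}}$. They include all the negative curves, and these generate $\Pic X_{\bar{k}}$ because $K_X^2 \leq 7$. So every geometric component $D$ of $\Delta$ is a $(-1)$-curve or a $(-2)$-curve.

Write $\operatorname{div}(\partial_t \wedge \partial_x) = \sum b_D D$. Contracting $\D t \wedge \D x$ with $\partial_x$ shows that $b_D \geq 1$. We identify $H^0(X,-K_X)$ with the space of polynomials in $t$ and $x$ which have a pole of order at most $b_D$ along each $D$. The subspace $\mathcal{W} = H^0(X,-K_X-\Delta)$ contains the constants.

As $K_X^2 \geq 2$, the system $|-K_X|$ has no base point, so some section $f$ has degree $l$ in $x$. The operator $\partial_x$ acts nilpotently on each space $H^0(D,-K_X|_D)$, and these spaces have dimension at most two. Hence $\partial_x^{l-1} f \in \mathcal{W}$. This element has the form $a(t) x + b(t)$ with $a \neq 0$. If $c \in \bar{k}$ is a root of $a$, then
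\begin{equation*}
\frac{a(t) x + b(t) - b(c)}{t-c}
\end{equation*}
is a polynomial of the same form. It lies in $\mathcal{W} \otimes \bar{k}$, since $t$ has a pole along every $D$. By induction on the degree of $a$, the linear equation $\partial_x f_0 = 1$ has a solution in $\mathcal{W} \otimes \bar{k}$, and hence in $\mathcal{W}$.

We take $f_0$ as the new coordinate $x$. This changes neither $\partial_x$ nor $\partial_t \wedge \partial_x$. Now $\D x$ has a pole of order at most $b_D$ along each $D$. Its contraction with $\partial_t \wedge \partial_x$, which is $\pm \partial_t$, is therefore regular on $X$. So all the translations of $\mathbf{A}^2$ extend to $X$. Chambert-Loir and Tschinkel \cite{CLT} proved \eqref{Formula} for the open orbit of any smooth projective equivariant compactification of a vector group, and this finishes the proof of Theorem \ref{Theorem dP}.

\subsection{Proof of Corollaries \ref{Corollary A5} and \ref{Corollary A7}}

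The only singular point of the cubic surface is $(0:0:0:1)$, and it has type $\mathbf{A}_5$. The surface of degree two is branched along the two conics $x_0 x_2 - x_1^2 = \pm x_0^2$, which meet at a single point with multiplicity four, so it has type $\mathbf{A}_7$. Both types appear in \cite[Corollary 1.1]{CP}. The actions of $\Ga$ are given respectively by
\begin{align*}
(x_2,x_3) & \mapsto (x_2 + u x_0, \, x_3 + 2 u x_2 + u^2 x_0), \\
(x_1,x_2) & \mapsto (x_1 + u x_0, \, x_2 + 2 u x_1 + u^2 x_0).
\end{align*}
On each surface, the lines are the components of the curve $x_0 = 0$, and they are defined over $k$. The two planes of the tangent cone at the singular point are also defined over $k$, and hence so are all the $(-2)$-curves. Thus $\rho = 7$ in the first case and $\rho = 8$ in the second. Both corollaries now follow from Theorem \ref{Theorem dP}.

\end{document}
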